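\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\eop}{\hfill$\spadesuit$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Counting multiplicative and simultaneous\\ Diophantine approximations on planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
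\maketitle

\begin{abstract}
Let $D_1\supseteq D_2\supseteq\cdots$ be subsets of $[0,\frac12]^2$, each closed under decreasing either coordinate. Let $N(\by,Q)$ count the $q\le Q$ with $(\|qy_1\|,\|qy_2\|)\in D_q$, and put $\Psi(Q)=4\sum_{q\le Q}|D_q|$. We prove that almost every point $\by$ of a $C^{(3)}$ non-degenerate planar curve satisfies $N=\Psi+O(\Psi^{1/2}(\log\Psi)^{O(1)})$ when $\Psi$ is unbounded, however slowly it grows, and that $N$ is bounded otherwise. The exponent $1/2$ is optimal. For rectangles this sharpens the weighted Khintchine type theorem of Beresnevich and Velani. For hyperbolic regions it replaces the recent divergence theorem of Datta and Jana by an asymptotic formula, valid for every monotonic approximating function.
\end{abstract}

\section{Introduction}

\subsection{Background: rectangles, hyperbolas and general regions}

Write $\|x\|$ for the distance from $x$ to $\Z$. By an \emph{approximating function} we mean a positive non-increasing function on $\N$. For $\by=(y_1,y_2)\in\R^2$, the weighted and the multiplicative problems of simultaneous approximation concern the solutions $q\in\N$ of
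\begin{equation}\label{wt}
\|qy_1\|<\psi_1(q),\qquad \|qy_2\|<\psi_2(q)
\end{equation}
and of
\begin{equation}\label{mult}
\|qy_1\|\,\|qy_2\|<\psi(q)
\end{equation}
respectively. Gallagher \cite{Ga} treated the two at once. Call $D\subseteq[0,\frac12]^2$ a \emph{down-set} if $[0,u]\times[0,v]\subseteq D$ whenever $(u,v)\in D$. A nested sequence $D_1\supseteq D_2\supseteq\cdots$ of down-sets will be called an \emph{approximating sequence}. Given one, put
\[
N(\by,Q):=\#\{q\le Q:\ (\|qy_1\|,\|qy_2\|)\in D_q\},\qquad \Psi(Q):=4\sum_{q\le Q}|D_q| ,
\]
where $|\cdot|$ is Lebesgue measure. The following is contained in \cite{Ga}.

\medskip
\noindent{\bf Theorem G (1962).} {\em For almost every $\by\in\R^2$, the function $N(\by,\cdot)$ is unbounded if and only if $\Psi$ is unbounded.}
\medskip

\noindent{\em The counting theory.\ } Schmidt \cite{Sc} proved for (\ref{wt}) that $N(\by,Q)\sim\Psi(Q)$ almost everywhere when $\Psi$ is unbounded, with an explicit error term. The corresponding formula for (\ref{mult}) is due to Wang and Yu \cite{WY}.

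\subsection{Approximation restricted to planar curves}

A planar curve $\cC$ is \emph{non-degenerate} if its curvature is non-zero almost everywhere. Here and below, `almost everywhere' on $\cC$ refers to arc length. Beresnevich and Velani \cite[Theorem~1]{BV} proved the following.

\medskip
\noindent{\bf Theorem BV (2007).} {\em Let $\cC$ be a $C^{(3)}$ non-degenerate planar curve and let $\psi_1,\psi_2$ be approximating functions with $\sum\psi_1(q)\psi_2(q)=\infty$. Then {\rm(\ref{wt})} has infinitely many solutions for almost every $\by\in\cC$.}
\medskip

For rational quadrics they also proved the convergence statements for both (\ref{wt}) and (\ref{mult}). Badziahin and Levesley \cite{BL} extended these to all $C^{(3)}$ non-degenerate planar curves. On non-degenerate manifolds in $\R^n$, the weighted zero--full law and the multiplicative convergence theorem are due to Beresnevich, Datta and Yang \cite{BDY}; for the latter see also \cite{CSTY}. Very recently Datta and Jana \cite{DJ} obtained the multiplicative divergence theorem in the plane.

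\medskip
\noindent{\bf Theorem DJ (2026).} {\em Let $\cC$ be a $C^{(3)}$ non-degenerate planar curve and let $\psi$ be an approximating function with $\sum\psi(q)\log q=\infty$. Then {\rm(\ref{mult})} has infinitely many solutions for almost every $\by\in\cC$.}
\medskip

These theorems do not say how many solutions there are. Dodson, Rynne and Vickers \cite{DRV} counted simultaneous approximations on manifolds under curvature conditions that exclude curves. Harman \cite{Ha} counted them on certain curves, but for functions so large that every point is approximable. This leaves two natural questions.

\medskip
\noindent{\bf Problem 1:} Does Theorem G hold on $\cC$ for every approximating sequence?

\smallskip
\noindent{\bf Problem 2:} If so, is $N(\by,Q)\sim\Psi(Q)$ almost everywhere on $\cC$ in the divergence case, in particular for (\ref{mult}), and how large is the error?

\subsection{Statement of results}

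\subsubsection{The asymptotic formula}

\begin{theorem}\label{t1}
Let $\cC$ be a $C^{(3)}$ non-degenerate planar curve and let $(D_q)$ be an approximating sequence. Then for almost every $\by\in\cC$ and all $Q\in\N$,
\begin{equation}\label{main}
N(\by,Q)=\Psi(Q)+O\Big((\Psi(Q)+1)^{1/2}\log^{\kappa}(\Psi(Q)+2)\Big)
\end{equation}
with $\kappa=52$. If $\Psi(Q)$ grows no faster than a power of $\log Q$, one may take $\kappa=3$. The implied constant is independent of $Q$.
\end{theorem}

Thus $N(\by,\cdot)$ is almost surely bounded exactly when $\Psi$ is, and Problem 1 has a positive answer. For (\ref{wt}) with $\psi_1,\psi_2\le\frac12$ the main term is $4\sum_{q\le Q}\psi_1(q)\psi_2(q)$, which gives a quantitative form of Theorem BV. For $\psi\le\frac14$, the part of $[0,\frac12]^2$ on which $uv<\psi$ has area $\psi\log(e/4\psi)$. So the next statement is a special case of Theorem \ref{t1}.

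\begin{theorem}\label{t2}
Let $\cC$ be as above and let $\psi\le\frac14$ be an approximating function. For almost every $\by\in\cC$, the number of solutions $q\le Q$ of {\rm(\ref{mult})} is given by {\rm(\ref{main})} with
\[
\Psi(Q)=4\sum_{q\le Q}\psi(q)\log\frac{e}{4\psi(q)} .
\]
\end{theorem}

For example, fix $c>0$. At almost every point of $\cC$, Littlewood's inequality $q\|qy_1\|\|qy_2\|<c$ has
\[
2c(\log Q)^2+O\big(\log Q\,(\log\log Q)^3\big)
\]
solutions up to $Q$. The inequality $q(\log q)^2\|qy_1\|\|qy_2\|<1$ has $(4+o(1))\log\log Q$ solutions.

\subsubsection{Sharpness}

\begin{theorem}\label{t3}
Let $\cC$ be as above.
\begin{itemize}
\item[\rm(a)] There is an approximating function $\psi$, with $\Psi$ unbounded, for which the error in Theorem \ref{t2} fails to be $o(\Psi^{1/2})$ at almost every point of $\cC$. The same holds for {\rm(\ref{wt})} with $\psi_1=\psi_2$.
\item[\rm(b)] Theorem \ref{t1} is false for every $\kappa<\frac12$.
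\end{itemize}
\end{theorem}

\noindent{\em Remark on the proof.\ } We cut the region into dyadic cells. The difficulty with (\ref{mult}) is that about $\log q$ cells of different shapes produce intervals of the same length on the curve, and their overlaps must be controlled. We sort the cells by this length and show that different lengths behave like martingale differences. Cells of a given length are divided into boundedly many families. The moments of each family are compared with moments on a space of lattices.

The deepest input is the effective equidistribution theorem in the preprint \cite{DJ}, which rests on Yang's theorem \cite{Ya}. The idea of using such a theorem inside one narrow cone of shapes comes from Chow and Yang \cite{CY} and is also used in \cite{DJ}. One cone suffices for divergence, but counting requires all of them. This includes the very eccentric cells, for which that theorem is too weak and we work on a different space. Our linearisation of the curve off an exceptional set follows Beresnevich and Yang \cite{BY}.

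\section{Preliminaries}

We write $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$, and $\lambda_1(L)$ is the length of a shortest non-zero vector of a lattice $L$. Apart from a null set, $\cC$ is a countable union of arcs
\[
\gamma(x)=(x,f(x)),\qquad x\in I,
\]
where $I$ is a compact dyadic interval, $f$ is $C^{(3)}$ near $I$, and $f'$ and $f''$ do not vanish on $I$. We fix such an arc, short enough for Lemmas \ref{bkm} and \ref{dj} below to apply. Let $\mu$ be normalised Lebesgue measure on $I$. Implied constants may depend on the arc, and those in $\ll_x$ and $O_x$ also on $x$. We always assume that $1,x,f(x)$ are rationally independent, which is so for almost every $x$.

\subsection{Diophantine estimates on a curve}

The first lemma is the planar case of \cite[Theorem 1.4]{BKM}.

\begin{lemma}\label{bkm}
Let $0<\Delta\le1$, $K>0$ and $T_1\ge T_2\ge1$, with $\Delta KT_2\le1$. The set of $x\in I$ for which
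\[
\|\ba\cdot\gamma(x)\|<\Delta,\qquad|\ba\cdot\gamma'(x)|<K,\qquad|a_1|<T_1,\qquad|a_2|<T_2
\]
has a solution $\ba\in\Z^2\setminus\{0\}$ is of measure $\ll\Delta^{1/3}+(\Delta KT_2)^{1/9}$.
\end{lemma}

Take $T_1=T_2=2^h$, $K=3$ and $\Delta=2^{-h}h^{-10}$, and apply the Borel--Cantelli lemma. For almost every $x$ this gives
\begin{equation}\label{flat}
\|\ba\cdot\gamma(x)\|\gg_x\frac{1}{|\ba|\log^{10}(2|\ba|)}\qquad\text{whenever }\ba\ne0\text{ and }|\ba\cdot\gamma'(x)|\le2 .
\end{equation}
We also use one case of the multiplicative convergence theorem (\cite{BL}, \cite[Theorem 1.2]{BDY}): for almost every $x$,
\begin{equation}\label{conv}
q\,\|qx\|\,\|qf(x)\|\ge(\log q)^{-3}\qquad\text{for all large }q .
\end{equation}

\subsection{Lattices in three dimensions}

Let $X$ be the space of unimodular lattices in $\R^3$, with its invariant probability measure. Put
\[
\Lambda_x:=\{(q,\ qx-p_1,\ qf(x)-p_2):\ q,p_1,p_2\in\Z\}\in X .
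\]
For a function $\phi$ on a homogeneous space, $\Lip(\phi)$ denotes $\sup|\phi|$ plus the Lipschitz constant of $\phi$ under the action of a fixed neighbourhood of the identity.

\begin{lemma}\label{dj}
There is an $\eta>0$ such that for all $i\ge j>0$ and all bounded Lipschitz $\phi$ on $X$,
\[
\int_I\phi\big(\diag(2^{-i-j},2^i,2^j)\Lambda_x\big)\,d\mu(x)=\int_X\phi+O\big(2^{-\eta j}\Lip(\phi)\big).
\]
\end{lemma}

Up to the order of the coordinates this is \cite[Theorem 2]{DJ}, except that the norm there is the supremum of the derivatives of $\phi$ up to a fixed order $m$. Convolving $\phi$ with a bump of width $\rho$ on the group changes it by $O(\rho\Lip(\phi))$ and makes that norm $O(\rho^{-m}\Lip(\phi))$. So the Lipschitz form follows, with a smaller $\eta$.

For a bounded measurable $F:\R^3\to\R$ of compact support, put $\Theta_F(\Lambda):=\sum_{w\in\Lambda\setminus\{0\}}F(w)$. By the formulae of Siegel and Rogers \cite{Ro,Sc2}, $\Theta_F$ has mean $\int F$ and variance $\ll\int F^2$ on $X$. Since $|z|^s\le|z|+|z|^2$ for $1\le s\le2$, it follows that
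\begin{equation}\label{rogers}
\int_X\Big|\Theta_F-\int F\Big|^s\ll\int F\qquad\text{if }0\le F\ll1\text{ and }1\le s\le2 .
\end{equation}

\subsection{Planar lattices with a character}

Let $Y$ be the space of pairs $(L,\chi)$, where $L\subset\R^2$ is a unimodular lattice and $\chi:L\to\T$ is a homomorphism. We give $L$ the invariant probability measure and, for fixed $L$, take $\chi$ uniformly distributed. The group $\SL_2(\R)\ltimes\R^2$ acts on $Y$: a matrix $g$ sends $(L,\chi)$ to $(gL,\chi\circ g^{-1})$, and a vector $\xi$ adds $w\mapsto\xi\cdot w$ to $\chi$. We write points of $\R^2$ as $w=(w_0,w_1)$.

\begin{lemma}\label{mom}
Let $F:\R^2\times\T\to[0,1]$ be measurable, with compact support contained in $\{w_0>0\}$. Put $\Theta_F(L,\chi):=\sum_{w\in L}F(w,\chi(w))$. Then for $1\le s<2$,
\[
\int_Y\Big|\Theta_F-\int F\Big|^s\ll(2-s)^{-s}\int F .
\]
\end{lemma}

\pf Let $\Theta^*_F$ be the same sum restricted to primitive $w$, and put $\bar F(w)=\int_\T F(w,\theta)\,d\theta$. Distinct primitive vectors with $w_0>0$ are linearly independent. So for fixed $L$ the corresponding values $\chi(w)$ are uniform and pairwise independent. Given $L$, the mean of $\Theta_F^*$ is therefore $\sum_{w\text{ primitive}}\bar F(w)$, and its variance is at most this same sum. As a function of $L$, the sum has mean $\zeta(2)^{-1}\int\bar F$ and variance $\ll\int\bar F^2$; see \cite[\S4]{AM} or \cite{KY}. As in (\ref{rogers}), we deduce that
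\[
\int_Y\Big|\Theta^*_F-\zeta(2)^{-1}\int F\Big|^s\ll\int F .
\]
Now $\Theta_F=\sum_{n\ge1}\Theta^*_{F_n}$, where $F_n(w,\theta)=F(nw,n\theta)$ has integral $n^{-2}\int F$. The lemma follows from Minkowski's inequality and $\sum n^{-2/s}\ll(2-s)^{-1}$. \eop

For $H\ge1$ and $x\in I$, define $z_x=(L_x,\chi_x)\in Y$ by
\begin{equation}\label{zx}
L_x:=\{(q/H,\ H(qx-p)):q,p\in\Z\},\qquad\chi_x\big(q/H,\ H(qx-p)\big):=qf(x) .
\end{equation}
These curves are the non-linear horocycle sections of Elkies and McMullen \cite{EM}. Effective equidistribution theorems on $Y$ were obtained from exponential sums in \cite{St,BrV,Vi}. We prove the version we need in the same spirit.

Below, $\bar p$ is the inverse of $p$ modulo $q$. We write $q^\sharp$ for the powerful part of $q$, that is, $q$ divided by the primes which divide it exactly once.

\begin{lemma}\label{exp}
Let $q\in\N$, $l,n\in\Z$ with $n\ne0$, and $\sigma\in\R$. Then
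\[
S:=\sum_{\substack{(p,q)=1\\(p+\sigma)/q\in I}}e\Big(\frac{l\bar p}{q}+nqf\Big(\frac{p+\sigma}{q}\Big)\Big)\ll\big(|n|(1+|l|)\big)^{1/2}(q^\sharp)^{1/4}q^{19/20}.
\]
\end{lemma}

\pf Suppose $l=0$, and remove the coprimality condition by M\"obius inversion. For $d\mid q$, the sum over multiples of $d$ has length $\ll q/d$, and the second derivative of its phase has size $\asymp|n|d^2/q$. By van der Corput's second derivative test it is $\ll(|n|q)^{1/2}$. Summing over $d$ gives more than is required.

Suppose $l\ne0$ and put $R=\lceil q^{1/10}\rceil$. By van der Corput's differencing inequality,
\[
|S|^2\ll\frac{q^2}{R}+q\max_{1\le h\le R}|S_h| ,
\]
where $S_h$ is the correlation of the summand with its shift by $h$. The smooth part of the phase of $S_h$ is $nq\big(f(\frac{p+h+\sigma}{q})-f(\frac{p+\sigma}{q})\big)$, which has total variation $\ll|n|h$. Partial summation and completion give
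\[
S_h\ll|n|h\log(2q)\max_{c\in\Z}\Big|\sum_{\substack{p\bmod q\\(p(p+h),q)=1}}e\Big(\frac{l\,\overline{p+h}-l\bar p+cp}{q}\Big)\Big| .
\]
Factor the complete sum by the Chinese remainder theorem. At a prime $\ell$ that divides $q$ exactly once and does not divide $lh$, the rational function has two distinct finite poles, both simple. Weil's bound \cite{Pe} then shows that the factor is at most $4\sqrt\ell$ in modulus. Bounding the other factors trivially, we find that the complete sum is at most $4^{\omega(q)}(q\,q^\sharp|l|h)^{1/2}$. Hence
\[
|S|^2\ll q^{19/10}+|n|\,(|l|q^\sharp)^{1/2}q^{17/10},
\]
which proves the lemma. \eop

\begin{lemma}\label{wall}
There is an $\eta>0$ such that for all $H\ge1$ and all bounded Lipschitz $\phi$ on $Y$,
\[
\int_I\phi(z_x)\,d\mu(x)=\int_Y\phi+O\big(H^{-\eta}\Lip(\phi)\big).
\]
\end{lemma}

\pf Smoothing as after Lemma \ref{dj}, it suffices to obtain an error $O(H^{-\eta})$ when the derivatives of $\phi$ up to a large fixed order are bounded by $1$. Expand in $\chi$:
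\[
\phi(L,\chi)=\sum_{w\in L}c(L,w)\,e(\chi(w)).
\]
The action of $\xi\in\R^2$ multiplies $e(\chi(w))$ by $e(\xi\cdot w)$. Hence $c(L,w)\ll(1+|w|)^{-8}$, and the same bound holds for the first two derivatives of $g\mapsto c(gL,gw)$ at the identity.

The term $w=0$ contributes $\int_Y\phi+O(H^{-\eta})$, by the effective equidistribution of expanding horocycle segments in $\SL_2(\R)/\SL_2(\Z)$; see \cite[\S2.4]{KM}. The non-zero vectors with $q=0$ contribute $O(H^{-8})$. Every other vector of $L_x$ is uniquely of the form $nw$, where
\[
n\in\Z\setminus\{0\},\qquad w=(q/H,u),\qquad u=H(qx-p),\qquad q\ge1,\qquad(p,q)=1 .
\]
Let $L(\theta)$ be the lattice with basis $w$, $\theta w+(0,H/q)$. It has period $1$ in $\theta$, and $L_x=L(\bar p/q)$. Changing $\theta$ amounts to applying the unipotent flow generated by $v\mapsto\det(w,v)\,w$. This generator annihilates $w$ and has norm $|w|^2$. Integrating by parts twice, we obtain
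\[
c(L(\theta),nw)=\sum_{l\in\Z}c_l(n,q,u)\,e(l\theta),\qquad c_l(n,q,u)\ll(1+|l|)^{-2}(1+|nw|)^{-4}.
\]

For fixed $n,q,p$, substitute $x=(p+u/H)/q$, so that $dx=du/(qH)$. For fixed $n,q,u,l$, the sum over $p$ is then the sum in Lemma \ref{exp} with $\sigma=u/H$. Summing over $l$ and integrating over $u$, we see that these vectors contribute
\[
\ll\frac1H\sum_{n\ge1}n^{-1/2}\sum_{q\ge1}\frac{(q^\sharp)^{1/4}q^{-1/20}}{(1+nq/H)^3}
\ll\frac1H\sum_{n\ge1}n^{-1/2}\Big(\frac Hn\Big)^{19/20}\ll H^{-1/20}.
\]
Here we used $\sum_{q\le Z}(q^\sharp)^{1/4}\ll Z$, which holds because $\sum m^{-3/4}$ converges over powerful $m$. \eop

\section{Proof of Theorem \ref{t1}}\label{s3}

{\bf Step 1: cells.\ } Put
\[
\cR:=\{(z,u,v)\in\R^3:\ z\ge1,\ (|u|,|v|)\in D_{\lfloor z\rfloor}\}.
\]
The part of $\cR$ with $z<Q+1$ has volume $\Psi(Q)$ and contains exactly $N(\gamma(x),Q)$ points of $\Lambda_x$. A \emph{cell} is a triple of integers $b=(t,i,j)$ with $t\ge0$ and $i,j\ge1$. To it we attach
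\[
B_b:=\{2^t\le z<2^{t+1},\ \ 2^{-i-1}<|u|\le2^{-i},\ \ 2^{-j-1}<|v|\le2^{-j}\},
\]
\[
V=V_b:=|B_b|=2^{t-i-j},\qquad g_b:=\diag(2^{-t},2^i,2^j).
\]
For an interval $P\subseteq\R$, put
\[
\cR_b(P):=\cR\cap B_b\cap\{z\in P\},\qquad N_b(P):=\#(\Lambda_x\cap\cR_b(P)).
\]
With $P=[1,Q+1)$ we have $N(\gamma(x),Q)=\sum_bN_b(P)$ and $\Psi(Q)=\sum_b|\cR_b(P)|$. The cells with bounded $t$ contribute $O(1)$ to both sums, so we assume that $t$ is large. Call $b$
\[
\text{\em small if }V<t^{-4},\qquad\text{\em moderate if }t^{-4}\le V\le2^{t^{1/4}},\qquad\text{\em large if }V>2^{t^{1/4}} .
\]

\medskip
\noindent{\bf Step 2: small cells.\ } Their total volume is $\ll\sum_t t^{-3}<\infty$. A point of $\Lambda_x$ in a small cell satisfies $q\|qx\|\|qf(x)\|<2t^{-4}$. By (\ref{conv}), there are almost surely only finitely many such points.

\medskip
\noindent{\bf Step 3: large cells.\ } In \S\ref{s4} we prove the following.

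\begin{proposition}\label{p1}
For almost every $x$, every cell with $V\ge1$ and every interval $P$,
\[
N_b(P)-|\cR_b(P)|\ll_x t^{10}V^{1/2}.
\]
\end{proposition}

Only the cells with $2^t\le Q$ and $B_b\cap\cR\ne\emptyset$ matter. For such a cell we have $B_{(t-1,i+1,j+1)}\subseteq\cR$, because the $D_q$ are nested down-sets. Hence
\[
V\le8\Psi(2^t)\le8\Psi(Q).
\]
If the cell is large, this forces $t\ll\log^4(\Psi(Q)+2)$. For each $t$ there are at most $t^2$ large cells. So their total error is $\ll_x\Psi(Q)^{1/2}\log^{52}(\Psi(Q)+2)$. If $\Psi(Q)$ grows no faster than a power of $\log Q$, then only finitely many large cells meet $\cR$, and their total error is $O(1)$.

\medskip
\noindent{\bf Step 4: moderate cells.\ } In \S\ref{s5} we prove the following.

\begin{proposition}\label{p2}
Let $\cB$ be any family of moderate cells with $i\ge j$. Put $N_\cB(P)=\sum_{b\in\cB}N_b(P)$ and $M(P)=\sum_{b\in\cB}|\cR_b(P)|$. Then for almost every $x$ and all $P=[1,Z)$,
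\[
N_\cB(P)-M(P)\ll_x(M(P)+1)^{1/2}\log^3(M(P)+2).
\]
\end{proposition}

The moderate cells with $i<j$ are covered by the same proposition after the two coordinates of the plane are interchanged. Since $M([1,Q+1))\le\Psi(Q)$, Steps 2--4 together give (\ref{main}). \eop

\section{Proof of Proposition \ref{p1}}\label{s4}

{\bf Step 1: smoothing.\ } Write points of $\R^3$ as $w=(w_0,w_1,w_2)$, and let $\Omega=g_b\cR_b(P)$. For each choice of the signs of $w_1$ and $w_2$, the corresponding part of $\Omega$ is, after reflection, the intersection of a bounded box with a set closed under decreasing each coordinate. The boundary of such a set is a uniformly Lipschitz graph over the plane orthogonal to $(1,1,1)$. So the $\ve$-neighbourhood of $\partial\Omega$ has volume $\ll\ve$.

Let $0<\ve\le\frac1{10}$. Convolve the indicator functions of the $\ve$-neighbourhood and of the $\ve$-interior of $\Omega$ with a bump of radius $\ve$. This gives smooth functions $F^\pm:\R^3\to[0,1]$ such that, uniformly in $b$ and $P$:
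\begin{itemize}
\item[(S1)] $F^-\le1_\Omega\le F^+$ and $\int(F^+-F^-)\ll\ve$;
\item[(S2)] $F^\pm$ is supported in $\cK_0:=\{\frac45\le w_0\le\frac{11}5,\ \frac3{10}\le|w_1|,|w_2|\le\frac65\}$;
\item[(S3)] for $m=1,2,3$, the derivatives of $F^\pm$ of order $m$ are $\ll\ve^{-m}$ and vanish outside a set of volume $\ll\ve$.
\end{itemize}
We also fix a smooth $F_0:\R^3\to[0,1]$ that equals $1$ near $\cK_0$ and is supported in
\[
\cK:=\{\tfrac12\le w_0\le3,\ \tfrac18\le|w_1|,|w_2|\le2\}.
\]

For $F=F^\pm$, properties (S2) and (S3) give
\begin{equation}\label{four}
\widehat F(\xi)\ll(1+|\xi|)^{-1}(1+\ve|\xi|)^{-2},\qquad\int_{\R^3}|\widehat F|\ll\ve^{-1}.
\end{equation}
The first bound is integration by parts. For the second, split the integral at $|\xi|=1/\ve$. By Cauchy--Schwarz and Plancherel it is $\ll\ve^{-1/2}\|\nabla F\|_2+\ve^{1/2}\|\nabla^2F\|_2\ll\ve^{-1}$.

\medskip
\noindent{\bf Step 2: Poisson summation.\ } Take $\ve=\frac1{10}V^{-1/2}$, and let $F=F^\pm$ correspond to $P=\R$. For general $P$, let $\omega=\omega^\pm(w_0)$ be the analogous one-dimensional smoothing of the interval $2^{-t}P\cap[1,2)$. Then $F_P:=\omega F$ satisfies (S1)--(S3) for $g_b\cR_b(P)$, and hence (\ref{four}). Moreover, uniformly in $P$,
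\[
\widehat{F_P}(\xi)\ll m(\xi):=\int_\R\frac{|\widehat F(\xi_0-\tau,\xi_1,\xi_2)|}{(1+|\tau|)(1+\ve|\tau|)}\,d\tau .
\]
Poisson's formula gives
\[
\Theta_{F_P}(g_b\Lambda_x)=V\sum_{(a_0,\ba)\in\Z^3}\widehat{F_P}(\xi),\qquad\xi=\big(2^t(a_0+\ba\cdot\gamma(x)),\,-2^{-i}a_1,\,-2^{-j}a_2\big).
\]
The zero term is $|\cR_b(P)|+O(V^{1/2})$. By (\ref{four}) and $V\le2^t$, the other terms with $\ba=0$ contribute $O(1)$. The remaining terms fall into two cases.

\medskip
\noindent{\bf Case (a): $|\ba\cdot\gamma'(x)|\le1$.\ } Consider the triples satisfying this inequality with $|\xi|\le U$, where $U\ge1$, and include the zero triple. They have $|\ba|\ll2^jU$ and $|a_0+\ba\cdot\gamma(x)|\le2^{-t}U$. Apply (\ref{flat}) to their differences. The numbers $a_0+\ba\cdot\gamma(x)$ are then separated by $\gg_x(2^jU)^{-1}\log^{-10}(2^jU)$. So the number of non-zero such triples is $\ll_x2^{j-t}U^2\log^{10}(2^jU)$. Summing over dyadic $U$ and using (\ref{four}), we bound the contribution of this case by
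\[
\ll_xV2^{j-t}\sum_U\frac{U\,(t+\log U)^{10}}{(1+\ve U)^2}\ll t^{10}V^{1/2}.
\]

\noindent{\bf Case (b): $|\ba\cdot\gamma'(x)|>1$.\ } These terms are bounded in total by a constant times $Z_b(x):=V\sum m(\xi)$, summed over the same triples. Note that $Z_b$ does not depend on $P$.

Fix $\ba\ne0$ and put $h=\ba\cdot\gamma$. We claim that for each $\theta$, the sum of $1/|h'(x)|$ over the $x\in I$ with $h(x)\equiv\theta\pmod1$ and $|h'(x)|>1$ is at most $|I|+2$. Indeed, $I$ splits into at most two intervals on which both $h$ and $|h'|$ are monotonic. On each of them, the root with least $|h'|$ contributes at most $1$. Every other root $x$ is at distance at least $1/|h'(x)|$ from the neighbouring root on the side where $|h'|$ is smaller. This proves the claim.

A change of variable now gives
\[
\int_IZ_b\,d\mu\ll V2^{-t}\log(1/\ve)\sum_{\ba\in\Z^2}\int_\R|\widehat F(\xi_0,2^{-i}a_1,2^{-j}a_2)|\,d\xi_0 .
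\]
Since $F=FF_0$, we have $|\widehat F|\le|\widehat F|*|\widehat{F_0}|$. So the last sum is $\ll2^{i+j}\int|\widehat F|$, and (\ref{four}) yields $\int_IZ_b\,d\mu\ll tV^{1/2}$. Thus $Z_b>t^5V^{1/2}$ only on a set of measure $\ll t^{-4}$. For each $t$ there are at most $t^2$ cells with $V\ge1$. By the Borel--Cantelli lemma, for almost every $x$ we have $Z_b\le t^5V^{1/2}$ for all but finitely many of these cells.

\medskip
Finally, $N_b(P)$ lies between the two values of $\Theta_{F_P}(g_b\Lambda_x)$, by (S1). The finitely many exceptional cells are absorbed in the implied constant. \eop

\section{Proof of Proposition \ref{p2}}\label{s5}

A solution belonging to a cell $b$ with $i\ge j$ persists while $x$ moves through a distance of order at most $2^{-k}$, where $k:=t+i$. We group the cells according to $k$, putting
\[
\cB_r:=\{b\in\cB:\ r^2\le k\le r^2+2r\}.
\]
Finitely many cells may be discarded, so $r$ is assumed large throughout. We have $\#\cB_r\ll r^6$, and for $b\in\cB_r$,
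\begin{equation}\label{ind}
V=2^{O(\sqrt r)},\qquad2t=r^2+j+O(r),\qquad2i=r^2-j+O(r).
\end{equation}
A dyadic subinterval of $I$ of length $2^{-(r^2-r)}$ will be called an \emph{$r$-interval}. Let $E_r$ be conditional expectation with respect to the $r$-intervals. Throughout, $\frac32\le s<2$ and $\|\cdot\|_s$ is the norm of $L^s(\mu)$. Implied constants do not depend on $r$, $s$ or $P$.

\medskip
\noindent{\bf Step 1: good intervals.\ } Let $J$ be an $r$-interval with left endpoint $x_0$, and let $b\in\cB_r$. Put
\[
T:=2^k|J|\in[2^r,2^{3r}],\qquad A:=2^{r/10}.
\]
Let $\Lambda(b,J)$ be the lattice of points
\[
w=\Big(2^{-t}q,\ \ 2^iT^{-1}(qx_0-p_1),\ \ 2^j\big(qf(x_0)-p_2-f'(x_0)(qx_0-p_1)\big)\Big).
\]
It has covolume $1/(TV)$, and its dual consists of the points
\[
\big(2^t(a_0+\ba\cdot\gamma(x_0)),\ \ -2^{-i}T\,\ba\cdot\gamma'(x_0),\ \ -2^{-j}a_2\big),\qquad(a_0,\ba)\in\Z^3 .
\]
Call $J$ \emph{good} if, for every $b\in\cB_r$, this dual has no non-zero vector of length at most $A$. Let $G_r$ be the union of the good $r$-intervals.

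Suppose that such a short vector exists for some $b$. Then $\ba\ne0$, since $A<2^t$. Also $|a_2|\le A2^j$ and $|a_1|\ll A2^i$. As $T^2\le2^k$ and $j\le i$, the mean value theorem gives, for all $x\in J$,
\[
|\ba\cdot\gamma'(x)|\ll A2^i/T,\qquad\|\ba\cdot\gamma(x)\|\ll A2^{-t}.
\]
Lemma \ref{bkm} applies with $\Delta KT_2\ll A^3/(TV)\ll2^{-r/2}$. Hence $\mu(I\setminus G_r)\ll r^62^{-r/18}$, and
\begin{equation}\label{ae}
\text{almost every $x$ lies in $G_r$ for all large $r$.}
\end{equation}

Now let $J$ be good. By the transference theorem, $\Lambda(b,J)$ has covering radius $\ll1/A$. In particular it has $\ll TV$ points in any fixed ball. Write $x=x_0+\sigma|J|$ with $0\le\sigma\le1$. By Taylor's theorem, the point of $g_b\Lambda_x$ given by the same $(q,p_1,p_2)$ as $w$ is
\begin{equation}\label{lin}
\big(w_0,\ u,\ w_2+\beta u+O(|w_0|2^{6r-r^2})\big),\qquad u=T(w_1+\sigma w_0),\quad\beta=2^{j-i}f'(x_0)\ll1 .
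\end{equation}
If this point is bounded then so is $w$. Consequently
\begin{equation}\label{few}
\text{for $x\in G_r$ and $b\in\cB_r$, the lattice $g_b\Lambda_x$ has $\ll2^{4r}$ points in any unit cube.}
\end{equation}
For a cube away from the origin, this follows by taking differences.

\medskip
\noindent{\bf Step 2: moments.\ } For each $b\in\cB_r$, let $F_b:\R^3\to[0,1]$ be supported in $\cK$ and have Lipschitz constant at most $2^r$. Put $F=\sum_{b\in\cB_r}F_b\circ g_b$. The sets $g_b^{-1}\cK$ have bounded overlap, so $0\le F\ll1$. We claim that
\begin{equation}\label{key}
\int_{G_r}\Big|\Theta_F(\Lambda_x)-\int F\Big|^s\,d\mu(x)\ll(2-s)^{-s}\int F+2^{-r}.
\end{equation}

Fix a small $\delta>0$, depending only on the exponents $\eta$ in Lemmas \ref{dj} and \ref{wall}. Divide $\cB_r$ into the family with $j\le\delta r^2$ and $O(\delta^{-2})$ further families, in each of which $j>\delta r^2$ and $j$ varies by at most $\delta^2r^2$. The number of families is bounded. So it suffices to prove (\ref{key}) when $F$ is the sum over a single family. Fix a cell $b=(t,i,j)$ in that family. The $O$-constants in the exponents below do not depend on $\delta$, once $r$ is large in terms of $\delta$.

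\medskip
\noindent{\bf Case (a): $j>\delta r^2$.\ } Let $g=\diag(2^{-i-j},2^i,2^j)$ and $F'=F\circ g^{-1}$. Then $\Theta_F(\Lambda_x)=\Theta_{F'}(g\Lambda_x)$ and $\int F'=\int F$. By (\ref{ind}), the indices of any two cells in the family differ by $O(\delta^2r^2)$. So the Lipschitz constant of $F'$ and the radius of its support are at most $2^{O(\delta^2r^2)}$. Since $g=\diag(V,1,1)g_b$, it follows from (\ref{few}) that $\lambda_1(g\Lambda_x)\ge2^{-5r}$ on $G_r$.

Let $\nu:X\to[0,1]$ be a Lipschitz function of $\log\lambda_1$, equal to $1$ when $\lambda_1\ge2^{-5r}$ and to $0$ when $\lambda_1\le2^{-5r-1}$. Put
\[
\phi:=\nu\,\Big|\Theta_{F'}-\int F\Big|^s .
\]
A lattice in the support of $\nu$ has at most $2^{O(\delta^2r^2)}$ points near the support of $F'$. Hence $\Lip(\phi)\le2^{O(\delta^2r^2)}$. By Lemma \ref{dj} and (\ref{rogers}), the left side of (\ref{key}) is at most
\[
\int_I\phi(g\Lambda_x)\,d\mu(x)\ll\int F+2^{-\eta\delta r^2+O(\delta^2r^2)} .
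\]
This gives (\ref{key}) if $\delta$ is small enough.

\medskip
\noindent{\bf Case (b): $j\le\delta r^2$.\ } Take $H=2^{r^2/2}$ in (\ref{zx}), and define a function on $\R^2\times\T$ by
\[
F'(w,\theta):=\sum_{m\in\Z}F(Hw_0,\ w_1/H,\ \theta+m).
\]
Then $0\le F'\ll1$, $\int F'=\int F$ and $\Theta_F(\Lambda_x)=\Theta_{F'}(z_x)$. By (\ref{ind}), every cell in the family has $t,i=r^2/2+O(\delta r^2)$. So the Lipschitz constant of $F'$ and the radius of its support are at most $2^{O(\delta r^2)}$.

Let $x\in G_r$. Each pair $(q,p_1)$ with $|q|\le2^t$ and $|qx-p_1|\le2^{-i}$ gives a point of $g_b\Lambda_x$ in $[-1,1]^2\times[-2^j,2^j]$. By (\ref{few}) there are $\ll2^{j+4r}$ such pairs. Considering the multiples of a shortest vector, we deduce that $\lambda_1(L_x)\ge2^{-O(\delta r^2)}$. Cut off $|\Theta_{F'}-\int F|^s$ below this level, as in Case (a). The result is a function $\phi$ on $Y$ with $\Lip(\phi)\le2^{O(\delta r^2)}$. By Lemmas \ref{wall} and \ref{mom}, the left side of (\ref{key}) is at most
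\[
\int_I\phi(z_x)\,d\mu(x)\ll(2-s)^{-s}\int F+2^{-\eta r^2/2+O(\delta r^2)} .
\]
Again (\ref{key}) follows if $\delta$ is small enough.

\medskip
\noindent{\bf Step 3: conditional means.\ } Fix a bounded interval $P$ and a sign. Let $\ve=2^{-r^{3/4}}$. For $b\in\cB_r$, let $F_b$ be the corresponding smoothing of $g_b\cR_b(P)$ from \S\ref{s4}; it is zero if that set is empty. Put
\[
F_{(r)}:=\sum_{b\in\cB_r}F_b\circ g_b,\qquad S_r(x):=1_{G_r}(x)\Big(\Theta_{F_{(r)}}(\Lambda_x)-\int F_{(r)}\Big).
\]
By (S1) and (\ref{ind}),
\begin{equation}\label{mass}
\int F_{(r)}=\sum_{b\in\cB_r}|\cR_b(P)|+O(r^{-2}).
\end{equation}

Let $J$ be a good $r$-interval. By (\ref{lin}), the mean of $\Theta_{F_b}(g_b\Lambda_x)$ over $J$ equals $\sum_{w\in\Lambda(b,J)}h(w)+O(2^{-r})$, where
\[
h(w):=\int_0^1F_b(w_0,u,w_2+\beta u)\,d\sigma=\frac1{Tw_0}\int_{Tw_1}^{T(w_1+w_0)}F_b(w_0,u,w_2+\beta u)\,du .
\]
The first expression shows that $\int Th=\int F_b$. The second shows that $Th$ is bounded and has bounded support. It also shows that $Th$ has gradient $\ll1/\ve$ outside the slabs $|w_1|\le2/T$ and $|w_0+w_1|\le2/T$.

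The Voronoi cells of $\Lambda(b,J)$ have volume $1/(TV)$ and diameter $\ll1/A$. Those that meet both a slab and the support of $h$ have total volume $\ll1/A$. Comparing the sum with the integral, we get
\[
\sum_{w\in\Lambda(b,J)}h(w)=V\int F_b+O\Big(\frac V{\ve A}\Big).
\]
Since $V\int F_b=\int F_b\circ g_b$, summing over $b\in\cB_r$ gives
\begin{equation}\label{low}
|E_rS_r|\ll2^{-r/11}\qquad\text{on }I .
\end{equation}

Next, let $x$ and $x'$ lie in the same $(r+2)$-interval. Then $|x-x'|\le2^{-k-r}$ for every $b\in\cB_r$. So a bounded point of $g_b\Lambda_x$ moves by $O(2^{-r})$ when $x$ is replaced by $x'$. With $F_*:=\sum_{b\in\cB_r}F_0\circ g_b$, this gives
\[
|S_r(x)-S_r(x')|\ll2^{-r}\ve^{-1}\,1_{G_r}(x)\,\Theta_{F_*}(\Lambda_x).
\]
We have $\int F_*\le2^{O(\sqrt r)}$. Applying (\ref{key}) to $F_*$, we obtain
\begin{equation}\label{high}
\|S_r-E_{r+2}S_r\|_s\ll(2-s)^{-1}2^{-r/2}.
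\end{equation}

\medskip
\noindent{\bf Step 4: summing over $r$.\ } For $r$ of a fixed parity, the functions $d_r:=E_{r+2}S_r-E_rS_r$ form a sequence of martingale differences. The inequality of von Bahr and Esseen \cite{vBE} states that such a sequence satisfies $\|\sum d_r\|_s^s\le2\sum\|d_r\|_s^s$. Here $\|d_r\|_s\le2\|S_r\|_s$, and $\|S_r\|_s$ is bounded by (\ref{key}). By (\ref{low}) and (\ref{high}), $\sum_r\|S_r-d_r\|_s\ll(2-s)^{-1}$. Write $W_P^\pm:=\sum_rS_r$ for the two choices of sign. In view of (\ref{mass}),
\begin{equation}\label{W}
\|W_P^\pm\|_s\ll(2-s)^{-1}(M(P)+1)^{1/s}.
\end{equation}
The sets $G_r$ do not depend on $P$. So by (S1), (\ref{ae}) and (\ref{mass}), almost every $x$ satisfies
\begin{equation}\label{sand}
W_P^-(x)-O_x(1)\le N_\cB(P)-M(P)\le W_P^+(x)+O_x(1)
\end{equation}
for all bounded intervals $P$ simultaneously.

\medskip
\noindent{\bf Step 5: conclusion.\ } Suppose first that $M([1,\infty))<\infty$. By (\ref{W}) and Fatou's lemma, $\liminf_{m\to\infty}|W^+_{[1,m)}|$ is almost surely finite. Since $N_\cB([1,Z))$ is non-decreasing in $Z$, it is bounded, by (\ref{sand}).

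Otherwise we use the usual dyadic argument, as in \cite{Sc}. Choose $1=Z_0<Z_1<\cdots$ with $M([1,Z_m))=m$. For an integer $n\ge2$ take $s=2-1/n$, so that $2^{n/s}\ll2^{n/2}$. For $0\le l\le n$, let $U_l$ be the maximum of $|W_P^\pm|$ over both signs and over the intervals
\[
P=[Z_{c2^l},Z_{(c+1)2^l}),\qquad0\le c<2^{n-l}.
\]
By (\ref{W}), $\|U_l\|_s^s\ll n^s2^{n-l}2^l$. Hence $\|\sum_lU_l\|_s\ll n^22^{n/2}$, and so $\sum_lU_l>n^32^{n/2}$ only on a set of measure $\ll n^{-3/2}$. Almost every $x$ avoids these sets for all large $n$.

For $m\le2^n$, the interval $[1,Z_m)$ is a disjoint union of intervals of the above kind, with at most one for each $l$. By (\ref{sand}),
\[
N_\cB([1,Z_m))-m\ll_xn^32^{n/2}\qquad(m\le2^n).
\]
Both $N_\cB([1,Z))$ and $M([1,Z))$ are non-decreasing in $Z$. The proposition for $Z_m\le Z<Z_{m+1}$ therefore follows from the estimates at the two endpoints. \eop

\section{Proof of Theorem \ref{t3}}

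{\bf Part (a).\ } For each $t\ge1$, choose $m_t\in\{1,\frac32\}$ independently and with equal probabilities. Let $\psi$ be constant on $[2^t,2^{t+1})$, with the value that makes $4|D_q|=m_t2^{-t}$. Here $D_q$ is the hyperbolic region or the square, as the case may be. Choose $\psi(1)$ so that $4|D_1|=1$. Since $m_{t+1}/2<m_t$, the function $\psi$ is non-increasing.

Fix $\by$. The $t$-th block contributes to $N-\Psi$ an integer minus $m_t$, and this contribution depends only on $m_t$. Its two possible values differ by at least $\frac12$. Let $e_n$ be the value of $N-\Psi$ at $Q=2^{n+1}-1$. By Erd\H os's form of the Littlewood--Offord lemma \cite{Er}, the probability that $|e_n|\le\ve\sqrt n$ is $\ll\ve+n^{-1/2}$. By Fatou's lemma, the probability that $e_n=o(\sqrt n)$ is therefore zero. Since $\Psi(2^{n+1}-1)\asymp n$, Fubini's theorem supplies the required $\psi$.

\medskip
\noindent{\bf Part (b).\ } Let $D_q=[0,\frac1{2q})\times[0,\frac12]$, so that $\Psi(Q)=\log Q+O(1)$. By Khintchine's theorem, for almost every $\by\in\cC$ there are infinitely many $q$ with
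\[
\|qy_1\|<\frac1{2qK^2},\qquad K:=\big(\tfrac12\log q\,\log\log q\big)^{1/2}.
\]
For such a $q$, every multiple $mq$ with $m\le K$ is counted by $N$. So between $q-1$ and $Kq$ the function $N$ increases by at least $K-1$, while $\Psi$ increases by $O(\log K)$. At one of the two endpoints the error is $\gg K\asymp(\Psi\log\Psi)^{1/2}$. \eop

\section{Final remarks: beyond planar curves}

One would expect $N\sim\Psi$ for approximating sequences on every non-degenerate manifold in $\R^n$, in particular for the multiplicative problem. We have not proved this. The main ingredient missing from the present method is an analogue of Lemmas \ref{dj} and \ref{wall} for $\SL_{n+1}(\R)$. The dimension also enters through the second bound in (\ref{four}), which gives square-root cancellation for an arbitrary monotonic boundary only when $n\le2$.

In the plane, three questions remain. The first is to find the least admissible $\kappa$, which lies between $\frac12$ and $52$; we have made no effort to reduce the upper value. The second is the inhomogeneous form of Theorem \ref{t1}. The third is whether the nesting of the $D_q$ can be weakened to monotonicity of their areas, which is all that Gallagher requires on $\R^2$.

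\end{document}
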